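\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Cr}{\mathrm{Cr}_2}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kb}{\overline{k}}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.} }

\title{Automorphisms of the plane Cremona group\\ over a perfect field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the perfect fields $k$ over which every automorphism of the plane Cremona group is inner up to an automorphism of $k$. They include all algebraically closed fields and all real closed fields. Over any infinite perfect field, we show that the only obstruction comes from Sarkisov links of Bertini type.\footnote{{\bf Keywords:} Cremona group, outer automorphism group, Sarkisov link, del Pezzo surface. {\bf AMS codes:} 14E07, 20F28, 14J26, 20E08.}
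\end{abstract}

\section{Introduction}

Let $k$ be a perfect field and let $\Cr(k)$ be the group of birational transformations of $\PP^2_k$. An automorphism of this abstract group is \emph{standard} if it is the composition of an inner automorphism with the action of an automorphism of $k$ on the coefficients. Let $\Delta(k)$ be the set of degrees of the finite extensions of $k$. Let $G_e\subseteq \Cr(k)$ be the subgroup of those transformations which factor into Sarkisov links none of which is of Bertini type (see Section~\ref{prelim}). Our results are the following.

\begin{theo}\label{A}
Let $k$ be a perfect field. Every automorphism of $\Cr(k)$ is standard if and only if $\Delta(k)$ contains none of the four sets
$$\{8\},\qquad \{2,7\},\qquad \{4,5\},\qquad \{2,3,5\}.$$
\end{theo}

\begin{theo}\label{B}
Let $k$ be an infinite perfect field. Every automorphism of $\Cr(k)$ agrees on $G_e$ with a standard automorphism.
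\end{theo}

In particular $\Out(\Cr(k))\simeq\Aut(k)$ if $k$ is algebraically closed, of any characteristic and cardinality, or real closed. Thus every automorphism of $\Cr(\mathbb R)$ is inner. The condition of Theorem~\ref{A} also holds if all finite extensions of $k$ have odd degree. It fails for finite fields and number fields.

\bigskip

The case $k=\mathbb C$ is a theorem of Déserti \cite{De06}, whose proof rests on uncountable abelian subgroups. Urech and Zimmermann \cite{UZ} asked whether her theorem holds over all fields and in all dimensions. They proved it in characteristic zero for the automorphisms that are homeomorphisms for the Zariski topology. Zikas \cite{Zi} then found counterexamples over $\mathbb C$ in dimension three. Theorem~\ref{A} answers the question in dimension two over every perfect field. Related rigidity theorems were proved by Kraft and Stampfli \cite{KS} for polynomial automorphisms, and by Regeta, Urech and van Santen \cite{RUS} for birational groups over uncountable algebraically closed fields of characteristic zero.

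\bigskip

We use the action of $\Cr(k)$ on the complex of Sarkisov links of Lamy and Zimmermann \cite{LZ}. They showed that a Bertini link at a point of degree $8$ splits $\Cr(k)$ as an amalgam. Our non-standard automorphisms come from splittings of this kind, following the idea used by Zikas in dimension three. This is the easier half of Theorem~\ref{A}. The main point is that no other link, and in particular no Geiser link, gives any freedom.

\bigskip

Here is an outline of the proof of Theorem~\ref{B}. In Section~\ref{stab} we normalise an automorphism $\alpha$ so that it is the identity on $\PGL_3(k)$. As in \cite{De07}, this relies on the rigidity of groups such as $\mathrm{SL}_3(\ZZ)$; over locally finite fields we use large finite subgroups instead. We then show that $\alpha$ is the identity on the groups attached to pencils of lines and of conics. For conics we use the classical method of recovering a projective plane from involutions \cite{Di}. In Section~\ref{rig} we associate to each del Pezzo vertex $X$ of the complex an element $c(X)\in \Cr(k)$, such that $\alpha$ is the conjugation by $c(X)$ on a large group depending on $X$. Along a link which is not of Bertini type, the two groups share translations of many elliptic fibrations. This forces $c$ to be constant.

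\section{Preliminaries}\label{prelim}

We write $G=\Cr(k)$ and $L=k(x,y)$. The standard automorphisms of $G$ are the conjugations by automorphisms of the field $L$ that preserve $k$. Surfaces and their Picard ranks are taken over $k$. Curves and points are geometric, unless they are called rational or closed.

A \emph{model} is a smooth projective surface with a birational map to $\PP^2_k$, up to isomorphism compatible with these maps. The group $G$ acts on models, and the stabiliser of $X$ is $\Aut(X)$. A model $Y$ \emph{dominates} $X$ if the induced map $Y\dashrightarrow X$ is a morphism. A \emph{plane} is a model isomorphic to $\PP^2_k$. A \emph{Mori model} is either a del Pezzo model of Picard rank one, or a model of Picard rank two with a conic bundle structure over $\PP^1$.

\begin{prop}[{\cite[Theorems 2.5 and 2.6]{Is96}; see also \cite{LS}}]\label{links}
A del Pezzo Mori model is a plane, a quadric, or a surface of degree $6$ or $5$. Any two Mori models are joined by a chain of Sarkisov links. Each link joins one of the following pairs.
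\begin{enumerate}
\item[(a)] A del Pezzo Mori model $X$ and a conic bundle obtained by blowing up a closed point of $X$. Either $X$ is a plane and the point has degree $1$ or $4$, or $X$ is a quadric and the point has degree $2$.
\item[(b)] Two conic bundles defining the same subfield of $L$.
\item[(c)] The two rulings of a model isomorphic to $\PP^1\times\PP^1$.
\item[(d)] Two del Pezzo Mori models obtained by the two extremal contractions of a del Pezzo model $Y$ of Picard rank two.
\end{enumerate}
\end{prop}

The \emph{degree} of a link of type (d) is $K_Y^2$. A \emph{Bertini link} is a link of degree one. Thus $G_e$ is the group of those $g$ such that $g\PP^2$ is joined to $\PP^2$ by a chain without Bertini links.

\begin{prop}[\cite{LZ}]\label{complex}
The graph of Mori models and links is the $1$-skeleton of a simply connected $G$-complex whose $2$-cells are the elementary relations. No $2$-cell contains a Bertini link.
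\end{prop}

Recall that the anticanonical map of a del Pezzo surface $Y$ of degree $d$ is an embedding if $d\geq3$. If $d=2$ it is a separable double cover of the plane, whose involution is the Geiser involution. If $d=1$ the surface carries the Bertini involution. Both involutions are central in $\Aut(Y)$ and act by $-1$ on $K_Y^\perp$. So they exchange the two extremal contractions when the Picard rank is two.

\bigskip

We shall often use the following remark.

\medskip
\noindent $(\ast)$ \emph{Let $F=k(u)$ be algebraically closed in $L$, with $u$ non-constant. If an infinite subset of $G$ fixes $F$ pointwise, then its fixed field is $F$.}

\medskip
\noindent Indeed, $L$ is finite over any strictly larger subfield.

A \emph{conic pencil} is a subfield $F=k(u)$ such that $L$ is the function field of a smooth conic $C$ over $F$. We denote by $S(F)\subseteq G$ the stabiliser of $F$ and by $B(F)=\Aut(C)$ its pointwise stabiliser. Let $Q$ be the quaternion algebra of $C$, with reduced norm $q$, and let $Q_0$ be the kernel of the reduced trace. Then $C$ is the conic $q=0$ in $\PP(Q_0)$, and $B(F)=Q^\times/F^\times$ acts by conjugation.

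\begin{lem}\label{cent}
An automorphism of the field $L$ that commutes with $B(F)$ is the identity.
\end{lem}

\begin{proof}
By $(\ast)$ it induces an automorphism $\rho$ of $F$. It therefore corresponds to a $\rho$-semilinear ring automorphism $g$ of $Q$, which acts trivially on $Q^\times/F^\times$. Let $z\in Q^\times\setminus F$ and write $g(z)=\lambda z$. For all but finitely many $a\in F$ the element $1+az$ is invertible, and so $\rho(a)\lambda=a$. By additivity this holds for all $a$. Hence $\lambda=1$ and $\rho=\mathrm{id}$, and $g$ is the identity.
\end{proof}

Suppose that $C(F)=\varnothing$, so that $Q$ is a division algebra. Each $F$-point $v$ of $\PP(Q_0)$ defines an element $\iota_v\in B(F)$, and distinct points define distinct elements. If $\langle\cdot,\cdot\rangle$ is the polar form of $q$, then $\iota_v$ acts on $\PP(Q_0)$ by
\begin{equation}\label{refl}
w\longmapsto w-\frac{\langle w,v\rangle}{q(v)}\,v .
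\end{equation}

\begin{lem}\label{invol}
Suppose that $C(F)=\varnothing$, and let $I$ be the set of all the $\iota_v$.
\begin{enumerate}
\item[(1)] The set $I$ consists of the elements of order two of $B(F)$, together with the identity in characteristic two. It generates $B(F)$.
\item[(2)] Three points $v_1,v_2,v_3$ are collinear if and only if $\iota_{v_1}\iota_{v_2}\iota_{v_3}\in I$. In this case $\iota_{v_1}$ conjugates $\iota_{v_2}\iota_{v_3}$ to its inverse.
\end{enumerate}
\end{lem}

\begin{proof}
The identity $z^2=\mathrm{tr}(z)z-q(z)$ gives the description of $I$. For $z\in Q^\times$ there is a non-zero $v\in Q_0$ with $\mathrm{tr}(zv)=0$, so $I$ generates. The trilinear form $\mathrm{tr}(v_1v_2v_3)$ on $Q_0$ is alternating, because $v^2\in F$ for $v\in Q_0$. It is non-zero, as one checks on $2\times2$ matrices. This gives the criterion in (2), and the last assertion follows from $(\iota_{v_1}\iota_{v_2}\iota_{v_3})^2=1$.
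\end{proof}

\bigskip

For the rest of this section, $k$ is infinite and $Y$ is a del Pezzo model of degree $d\geq2$. A pencil in $|-K_Y|$ defined over $k$ is \emph{good} if it has $d$ distinct base points, all rational, if all its members are integral, and if its general member is smooth.

\begin{lem}\label{good}
Good pencils are Zariski dense among the pencils in $|-K_Y|$.
\end{lem}

\begin{proof}
Let $\sum m_iA_i$ be a non-integral member of $|-K_Y|\simeq\PP^d$. The divisor $-K_Y-A_i$ is effective and non-zero, so $h^1(\mathcal O_{A_i})=h^0(K_Y+A_i)=0$. Hence $A_i$ is a smooth rational curve and $\dim|A_i|=-K_Y\cdot A_i-1$. It follows that the non-integral members form a set of dimension at most $d-2$, which a general pencil avoids.

A general pencil also has distinct base points and a smooth general member. For $d\geq3$ this is Bertini's theorem. For $d=2$ it holds because the double cover is separable and its differential has rank at least one everywhere.

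Finally, $d-1$ general points lie on a unique pencil, and a general pencil arises in this way. Since $Y(k)$ is dense, we may take these points rational. The last base point is then rational too.
\end{proof}

Fix a good pencil, given by a function $s\in L$. Let $Z\to Y$ be the blow-up of its base points, and let $E_p$ be the exceptional curve over a base point $p$. Then $s\colon Z\to\PP^1$ has integral fibres of class $-K_Z$. Its generic fibre $Z_\eta$ is a smooth curve of genus one. We record three consequences.

\begin{enumerate}
\item[(Z1)] Every curve of $Z$ other than a fibre has positive anticanonical degree. So all negative curves are $(-1)$-curves, a birational morphism from $Z$ to a model contracts disjoint $(-1)$-curves, and every model strictly dominated by $Z$ is del Pezzo.

\item[(Z2)] A class $D\in\Pic(Z)$ with $D\cdot K_Z=0$ defines a translation $\tau_D$ of $Z_\eta$, which we view in $G$. The kernel of $\Pic(Z)\to\Pic(Z_\eta)$ is $\ZZ K_Z$. Hence $\tau_D$ has infinite order if $D^2\neq0$.

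\item[(Z3)] Let $D$ be the fibre class of a conic bundle $Z\to\PP^1$, with conic pencil $F$. The induced map $Z_\eta\to\PP^1$ has degree two, and its involution $z\mapsto D-z$ lies in $B(F)$. For two conic bundles we therefore get $\tau_{D-D'}\in B(F)B(F')$.
\end{enumerate}

\begin{lem}\label{transl}
Let $f\in G$. Suppose that, for every good pencil on $Y$, the element $f$ commutes with some translation of infinite order of $Z_\eta$. Then $f=1$.
\end{lem}

\begin{proof}
By $(\ast)$, the fixed field of such a translation is $k(s)$. So $f$ preserves every good pencil.

Let $\mathcal M$ be the strict transform of the linear system $|-K_Y|$ under $f$. The projective isomorphism $f_*\colon|-K_Y|\to\mathcal M$ is given by the strict transform on a dense open set of members. The good pencils that meet this open set are dense by Lemma~\ref{good}, and $f_*$ maps each of them to itself. Hence $\mathcal M=|-K_Y|$, and $f_*$ preserves a dense set of lines of $\PP^d$. As $d\geq2$, it is the identity.

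Thus $f$ is a deck transformation of the anticanonical map. Either $f=1$, or $d=2$ and $f$ is the Geiser involution. The latter acts on $Z_\eta$ as the involution of a degree two map to $\PP^1$. It conjugates every translation to its inverse, so it is excluded.
\end{proof}

\section{Stabilisers of planes and of conic pencils}\label{stab}

In this section $k$ is infinite and $\alpha$ is an automorphism of $G$. We begin with the stabiliser $\PGL_3(k)$ of the plane $\PP^2$.

\begin{lem}\label{linear}
The group $\alpha(\PGL_3(k))$ is conjugate in $G$ to $\PGL_3(k)$.
\end{lem}

\begin{proof}
If $k$ is algebraic over a finite field, let $R$ range over the finite subfields of $k$ with $|\PSL_3(R)|>|W(E_8)|$. Otherwise let $R$ range over the infinite finitely generated subrings of $k$. Let $\Gamma=\Gamma_R\subseteq\PGL_3(k)$ be generated by the elementary matrices with entries in $R$. These groups form a directed family with union $\PSL_3(k)$.

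\claim{1} \emph{Let $\Gamma'$ be $\Gamma$ if $R$ is finite, and a subgroup of finite index of $\Gamma$ if $R$ is infinite. For a field $K\supseteq k$, there is no homomorphism $\Gamma'\to\PGL_2(K)^2$ with solvable kernel.}

\medskip
The group $\Gamma'$ is simple or Zariski dense in $\PGL_3$, so such a homomorphism would be injective. If $R$ is finite, the unitriangular subgroup of $\Gamma'$ is a non-abelian $p$-group, where $p$ is the characteristic. If $R$ is infinite, it is nilpotent and not virtually abelian. The group $\PGL_2(K)^2$ has no subgroup of either kind.

\claim{2} \emph{There is $f\in\Cr(\kb)$ with $f\alpha(\Gamma)f^{-1}\subseteq\PGL_3(\kb)$. It is unique up to left multiplication by $\PGL_3(\kb)$.}

\medskip
Suppose that $R$ is infinite. Then $\Gamma$ has property (T) \cite{EJ}, and hence property (FW). By \cite[Theorem 2]{CC}, an infinite subgroup of $\Cr(\kb)$ with property (FW) is birationally conjugate to a group of automorphisms of $\PP^2$, of $\PP^1\times\PP^1$ or of a Hirzebruch surface. Claim 1 leaves only $\PP^2$.

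Suppose that $R$ is finite. By the equivariant minimal model program \cite{Is79}, the group $\alpha(\Gamma)$ is conjugate to a group of automorphisms of a conic bundle, or of a del Pezzo surface of invariant Picard rank one. Claim 1 excludes conic bundles. On a del Pezzo surface, $\Gamma$ acts on the Picard lattice through a group of order at most $|W(E_8)|$, hence trivially. So the surface is $\PP^2$.

We turn to uniqueness. By Claim 1, the linear action of $\Gamma$ so obtained has no orbit with at most $8$ points. Suppose that a map of degree $e>1$ conjugates it to another linear action. The base points of this map, with their multiplicities $m_i$, are $\Gamma$-invariant. The equalities $\sum m_i=3(e-1)$ and $\sum m_i^2=e^2-1$ show that the largest multiplicity exceeds $e/3$ and is attained at most $8$ times. It is attained at a proper point, which gives a forbidden orbit. The claim is proved.

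\medskip
By uniqueness, one map $f$ works for all $R$. For $g\in\PGL_3(k)$ the map $f\alpha(g)$ works too, so $f\alpha(g)f^{-1}$ is linear. The Galois conjugates of $f$ also work. Hence the net defining $f$ is defined over $k$, and we may take $f\in G$.

We may therefore assume that $\alpha(\PGL_3(k))\subseteq\PGL_3(k)$. In the same way, some $f'\in G$ conjugates $\alpha^{-1}(\PGL_3(k))$ into $\PGL_3(k)$. The former group contains $\PGL_3(k)$, so $f'$ is linear by the uniqueness statement applied to the identity automorphism. The inclusion is thus an equality.
\end{proof}

\begin{prop}\label{lines}
After composition with a standard automorphism, $\alpha$ is the identity on $\PGL_3(k)$ and on $B(k(y))$.
\end{prop}

\begin{proof}
The automorphisms of $\PGL_3(k)$ are generated by inner automorphisms, field automorphisms and the inverse transpose \cite[Chapter IV]{Di}. By Lemma~\ref{linear}, we may assume that $\alpha$ induces the identity or the inverse transpose.

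The diagonal torus $T=\{(ax,by)\}$ is its own centraliser in $G$, since its eigenfunctions are the scalar multiples of monomials. The map $m=(xy,y)$ normalises $T$, and $\alpha$ acts on $T$ by $t\mapsto t^{\pm1}$. Hence $\alpha(m)=(axy,by)$ for some $a,b\in k^\times$.

Now $m$ conjugates the group $\{(x+\lambda,y)\}$ to the group $\{(x+\lambda y,y)\}$. The inverse transpose sends these groups to $\{(x,y)/(1-\lambda x)\}$ and $\{(x,y-\lambda x)\}$. The last one fixes $x$. If $\alpha$ induced the inverse transpose, $x\circ\alpha(m)=axy$ would be invariant under the maps $(x,y)/(1-\lambda x)$, which is false. So $\alpha$ is the identity on $\PGL_3(k)$.

For $f\in k(y)$ put $t_f=(x+f,y)$ and, if $f\neq0$, put $d_f=(fx,y)$. The $t_f$ form the centraliser of the linear group $\{t_{\lambda+\mu y}\}$. So $\alpha(t_f)=t_{\phi(f)}$, where $\phi$ is an additive bijection that fixes $k+ky$ pointwise. As $\alpha(d_f)$ commutes with all $(\lambda x,y)$, we have $\alpha(d_f)=(g_fx,h_f)$, with $g_f\in k(y)^\times$ and $h_f$ a Möbius function of $y$. The relation $d_ft_rd_f^{-1}=t_{fr}$ gives $\phi(fr)\circ h_f=g_f\,\phi(r)$. Therefore $g_f=\phi(f)\circ h_f$ and
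$$\phi(fr)=\phi(f)\cdot\bigl(\phi(r)\circ h_f^{-1}\bigr).$$
We know that $h_y=by$. Computing $\phi(y(y+1))$ in two ways gives
$$h_{y+1}^{-1}=\frac{y(y/b+1)}{y+1},$$
so $b=1$. Computing $\phi(yf)$ in two ways now gives $h_f=y$ for all $f$. Hence $\phi$ is a ring homomorphism fixing $k$ and $y$. So $\alpha$ fixes every $t_f$ and every $d_f$.

Finally let $w=(1/x,y)$. It normalises $T$ and the group of the $d_f$, so $\alpha(w)w$ commutes with $T$ and $d_y$. Thus $\alpha(w)=(\lambda/x,y)$. The product of $w$ with the linear map $(1-x,y)$ has order three, which forces $\lambda=1$. The elements $t_f$, $d_f$ and $w$ generate $B(k(y))=\PGL_2(k(y))$.
\end{proof}

From now on we assume that $\alpha$ is normalised as in Proposition~\ref{lines}. Then $\alpha^{-1}$ is normalised too. Conjugating by $\PGL_3(k)$, we see that $\alpha$ is the identity on $B(F)$ whenever $F$ is the pencil of lines through a rational point.

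\begin{prop}\label{conics}
Let $\Omega\subset\PP^2$ be a closed point of degree $4$, or a union of two closed points of degree $2$, with no three geometric points collinear. Let $F$ be the pencil of conics through $\Omega$. Then $\alpha$ is the identity on $B(F)$.
\end{prop}

\begin{proof}
Write $F=k(u)$, $B=B(F)$ and $S=S(F)$. The conic $C\subset\PP^2_F$ has an equation $q=q_0+uq_1$, where $q_0,q_1$ are defined over $k$. We identify $\PP^2_F$ with $\PP(Q_0)$.

Blow up $\Omega$ and, in the second case, contract the line through one of the two closed points. This gives a relatively minimal conic bundle with three or two singular fibres. The two components of each are Galois conjugate, so $C(F)=\varnothing$ and Lemma~\ref{invol} applies. Birational maps between relatively minimal conic bundles that respect the fibrations preserve the set of singular fibres \cite{Is79,Is96}. So the image of the natural homomorphism $\psi\colon S\to\PGL_2(k)$, whose kernel is $B$, preserves a set of three or two points. In particular, this image is solvable and its elementary abelian $2$-subgroups are finite.

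If $w\in\PP^2(k)$, formula~\eqref{refl} shows that $\iota_w$ preserves every line through $w$. Hence
\begin{equation}\label{const}
\alpha(\iota_w)=\iota_w\qquad\text{for all }w\in\PP^2(k).
\end{equation}

\claim{1} \emph{We have $\alpha(B)\subseteq S$.}

\medskip
We show that $\alpha(\iota_v)\in S$ by induction on the degree of a vector $v\in k[u]^3$. By~\eqref{const} we may assume that $v$ is not proportional to a constant vector. Choose $a\in k$ with $w_0=v(a)\neq0$, and write $v=w_0+(u-a)w$. For $\lambda\in k$, the vectors $v_\lambda=w+\lambda w_0$ have smaller degree than $v$. They give distinct points on the line through $v$ and $w_0$. By induction $s_\lambda=\alpha(\iota_{v_\lambda})$ lies in $S$.

By Lemma~\ref{invol} and~\eqref{const}, we have $s_\lambda^2=(\iota_{w_0}s_\lambda s_\mu)^2=1$. So the $\psi(s_\lambda)$ generate an elementary abelian $2$-group, which is finite. Hence infinitely many distinct products $s_\lambda s_\mu$ lie in $B$. By Lemma~\ref{invol}, the element $\alpha(\iota_v)$ conjugates each of them to its inverse. It therefore preserves their fixed field, which is $F$ by $(\ast)$.

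\claim{2} \emph{We have $\alpha(B)=B$.}

\medskip
Suppose that $s=\alpha(\iota_v)$ is not in $B$. Then $s$ is an involution that acts non-trivially on $F$. By Galois descent, $C$ comes from a conic $C_0$ over the fixed field $F^s$, and $s$ commutes with the subgroup $\Aut(C_0)$ of $B$. This subgroup is Zariski dense in $\PGL_2$, so it is not solvable. By Claim 1 for $\alpha^{-1}$, the centraliser of $\iota_v$ in $S$ is not solvable. But $\psi(S)$ is solvable, and so is the centraliser of a non-trivial element of $\PGL_2$. This contradiction gives $\alpha(B)\subseteq B$. The same argument applies to $\alpha^{-1}$.

\medskip
By Claim 2 and Lemma~\ref{invol}, there is a collineation $\theta$ of $\PP^2(F)$ with $\alpha(\iota_v)=\iota_{\theta(v)}$. It fixes $\PP^2(k)$ pointwise. By the fundamental theorem of projective geometry, $\theta$ is given on coordinates by a $k$-automorphism $\rho$ of $F$.

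For $v,w\in\PP^2(k)$, the element $\iota_v\iota_w\iota_v=\iota_{\iota_v(w)}$ is fixed by $\alpha$. If $v\neq w$, it follows from~\eqref{refl} that $\rho$ fixes $\langle w,v\rangle/q(v)$. This is a quotient of polynomials of degree at most one in $u$. Choose $v$ on a smooth member $q_0+aq_1=0$ of the pencil, and $w$ outside the tangent line at $v$. Then the quotient has a pole at $u=a$, so it generates $F$. Hence $\rho=\mathrm{id}$, and $\alpha$ fixes every $\iota_v$.
\end{proof}

\section{Rigidity of the automorphisms of the Cremona group}\label{rig}

In Sections~\ref{d3} to~\ref{end}, the field $k$ is infinite and $\alpha$ is normalised as in Proposition~\ref{lines}. For $c\in G$, consider the subgroup
$$H(c)=\{f\in G:\ \alpha(f)=cfc^{-1}\}.$$
The element $c^{-1}c'$ centralises $H(c)\cap H(c')$. Moreover
\begin{equation}\label{equiv}
gH(c)g^{-1}=H(\alpha(g)cg^{-1})\qquad\text{for all } g\in G.
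\end{equation}

For a plane $P=g\PP^2$, put $c(P)=\alpha(g)g^{-1}$. This does not depend on $g$, since $\alpha$ is the identity on $\PGL_3(k)$. A conic pencil is \emph{attached to $P$} if it is the pencil of lines through a rational point of $P$, or a pencil of conics of $P$ as in Proposition~\ref{conics}. By Section~\ref{stab} and~\eqref{equiv},
\begin{equation}\label{att}
B(F)\subseteq H(c(P))\qquad\text{whenever $F$ is attached to $P$.}
\end{equation}
We write $\ell$ for the class of a line of $P$, and we use the same notation for a class and its pullbacks.

\begin{lem}\label{planes}
If a del Pezzo model $Y$ of degree at least $2$ dominates two planes $P$ and $P'$, then $c(P)=c(P')$.
\end{lem}

\begin{proof}
Let $p,q$ be two base points of a good pencil on $Y$. By (Z1), the classes $\ell-E_p$ and $\ell-E_q$ are those of the pencils of lines through two rational points of $P$. By (Z3) and~\eqref{att}, the translation $\tau_{E_q-E_p}$ lies in $H(c(P))$. For the same reason it lies in $H(c(P'))$. It has infinite order by (Z2). We conclude by applying Lemma~\ref{transl} to $c(P)^{-1}c(P')$.
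\end{proof}

We now define $c(X)$ for the other del Pezzo Mori models $X$. Below, $p$ and $q$ are rational points of $X$ whose blow-up is del Pezzo. We use the following classical maps to a plane.
\begin{itemize}
\item If $X$ is a quadric with hyperplane class $h$, the projection from $p$ gives a plane $P(X;p)$ with $\ell=h-E_p$. It contracts the two lines through $p$.
\item If $X$ has degree $5$, blowing up $p$ and contracting the five conics through $p$ gives a plane $P(X;p)$ with $\ell=-K_X-2E_p$.
\item If $X$ has degree $6$, blowing up $p$ and contracting the three conics through $p$ gives a quadric with $h=-K_X-2E_p$. The projection from $q$ then gives a plane $P(X;p,q)$ with $\ell=-K_X-2E_p-E_q$.
\end{itemize}
Let $c(X)$ be the value of $c$ on any of these planes. To see that it is well defined, compare two given choices of points with a third, general one. Blowing up one of the given choices together with the general one gives a del Pezzo model of degree $6$, $3$ or $2$ respectively. It dominates the two corresponding planes, so Lemma~\ref{planes} applies. By construction and~\eqref{equiv},
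\begin{equation}\label{equivX}
H(c(gX))=gH(c(X))g^{-1}.
\end{equation}

Consider a link $X\leftarrow Y\to X'$ of type (d) and of degree $d\geq2$. We prove that $c(X)=c(X')$, distinguishing two cases. Fix a good pencil on $Y$. By Lemma~\ref{transl}, it suffices to find a translation of infinite order in $H(c(X))\cap H(c(X'))$. By (Z1), the base points may be viewed as rational points of $X$, and all the configurations of points used below are in general position.

\subsection{Links of degree at least three}\label{d3}

Let $p,q,r$ be three base points. We show that $\tau_{E_q-E_p}\in H(c(X))$.

Suppose that $X$ has degree $9$, $8$ or $5$. Let $P$ be $X$ in the first case and $P(X;r)$ in the other two. The pencils $\ell-E_p$ and $\ell-E_q$ are attached to $P$, and their difference is $E_q-E_p$.

Suppose that $X$ has degree $6$. The lines through $q$ in $P(X;p,r)$ and the lines through $p$ in $P(X;q,r)$ have classes
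$$-K_X-2E_p-E_r-E_q\qquad\text{and}\qquad -K_X-2E_q-E_r-E_p.$$
Their difference is again $E_q-E_p$.

In both cases (Z3) and~\eqref{att} give $\tau_{E_q-E_p}\in H(c(X))$. The same argument applies to $X'$. This translation has infinite order, so $c(X)=c(X')$.

\subsection{Links of degree two}\label{d2}

Let $\gamma$ be the Geiser involution of $Y$. Then $X'=\gamma X$, and $\gamma$ conjugates each translation to its inverse. By~\eqref{equivX}, every translation in $H(c(X))$ also lies in $H(c(X'))$. So, by (Z2), (Z3) and~\eqref{att}, it is enough to find two conic bundle classes $D,D'$ on $Z$ with $(D-D')^2\neq0$, each attached to a plane on which $c$ takes the value $c(X)$.

Let $p,q$ be the two base points. Let $\Omega$ be the closed point blown up by $Y\to X$, and let $E_\Omega$ be its exceptional divisor.

\medskip
\noindent\emph{$X$ is a plane.} Take $D=\ell-E_p$ and $D'=\ell-E_q$.

\medskip
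\noindent\emph{$X$ has degree $5$.} Take the lines through $q$ in $P(X;p)$ and the lines through $p$ in $P(X;q)$. Their classes are $D=-K_X-2E_p-E_q$ and $D'=-K_X-2E_q-E_p$, so $D-D'=E_q-E_p$.

\medskip
\noindent\emph{$X$ is a quadric.} Here $\Omega$ has degree $6$. Let $P=P(X;p)$. The morphism $Z\to P$ blows up a pair of points, the point $\Omega$ and the point $q$. The blow-up of $P$ at $\Omega$ is a cubic surface. On it, contract the six conics through five of the points of $\Omega$. This gives a plane $P'$ with $\ell'=5\ell-2E_\Omega$. By Lemma~\ref{planes} we have $c(P')=c(P)=c(X)$. Take $D=\ell-E_q$ and $D'=\ell'-E_q$. Then $(D-D')^2=-8$.

\medskip
\noindent\emph{$X$ has degree $6$.} Here $\Omega$ has degree $4$. Let $P=P(X;p,q)$. The morphism $Z\to P$ blows up a pair of points, a Galois-stable triple of points and the point $\Omega$. The quadratic transformation based at the triple gives a plane $P'$ dominated by $Z$, with $\ell\cdot\ell'=2$. By Lemma~\ref{planes} we have $c(P')=c(P)=c(X)$. Take the pencils of conics through $\Omega$ in $P$ and in $P'$, that is, $D=2\ell-E_\Omega$ and $D'=2\ell'-E_\Omega$. Then $(D-D')^2=-8$.

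\medskip
Thus $c(X)=c(X')$ in all four cases.

\subsection{Proof of Theorem~\ref{B}}\label{end}

We extend $c$ to the Mori models that are conic bundles. Say that a conic bundle with pencil $F$ has \emph{label} $c$ if $B(F)\subseteq H(c)$. By Lemma~\ref{cent}, it has at most one label. The label of a del Pezzo Mori model $X$ is $c(X)$. We check that if one end of a link which is not a Bertini link has a label, then the other end has the same label.

Consider a link of type (a). If $X$ is a plane, the pencil is attached to $X$. If $X$ is a quadric and $p$ is general, the pencil consists of the conics through two closed points of degree two in $P(X;p)$, so it is attached to that plane. In both cases~\eqref{att} shows that the conic bundle has label $c(X)$.

A link of type (b) does not change the pencil. For a link of type (c), the projection from a rational point gives a plane to which both rulings are attached. Links of type (d) were treated in Sections~\ref{d3} and~\ref{d2}.

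Now let $g\in G_e$. The plane $\PP^2$ has label $1$, and hence so does $g\PP^2$. This means that $\alpha(g)g^{-1}=1$, which proves Theorem~\ref{B}. \qed

\subsection{Bertini links and proof of Theorem~\ref{A}}

Let $X\leftarrow Y\to X'$ be a Bertini link, and let $\beta$ be the Bertini involution of $Y$. Then $\Aut(Y)=\Lambda\times\langle\beta\rangle$, where $\Lambda$ is the stabiliser in $\Aut(X)$ of the closed point that is blown up.

\begin{lem}\label{bertini}
A Bertini link exists if and only if $\Delta(k)$ contains one of the sets $\{8\}$, $\{2,7\}$, $\{4,5\}$, $\{2,3,5\}$. In that case it can be chosen so that $\Lambda$ is cyclic of order dividing $8$.
\end{lem}

\begin{proof}
A Bertini link amounts to a del Pezzo Mori model $X$ with a closed point of degree $r=K_X^2-1$ whose blow-up is del Pezzo. Suppose that one is given. If $X$ is a plane, then $8\in\Delta(k)$. In the other cases we use that $X$ has Picard rank one.
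\begin{itemize}
\item On a quadric, the Galois group exchanges the two rulings. So $\{2,7\}\subseteq\Delta(k)$.
\item In degree $6$, it is transitive on the two triples of disjoint lines and on the three conic classes. So $\{2,3,5\}\subseteq\Delta(k)$.
\item In degree $5$, it is transitive on the five conic classes. So $\{4,5\}\subseteq\Delta(k)$.
\end{itemize}

Conversely, suppose first that $k$ is finite. By \cite{LZ}, the plane has a closed point of degree $8$ whose blow-up is del Pezzo. The group $\Lambda$ acts faithfully on the eight geometric points and commutes with the Frobenius $8$-cycle. So it is cyclic of order dividing $8$.

Suppose that $k$ is infinite. For an extension $k'/k$ of degree $n$ and a model $X$, the Weil restriction of $X_{k'}$ is rational. Hence the tuples of conjugates of the points of $X(k')$ are Zariski dense in $X(\kb)^n$, and we may choose general closed points of degree $n$.

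A quadratic extension gives a rational quadric of Picard rank one, namely the Weil restriction of $\PP^1$. Blowing up a general point of degree $3$ on it and contracting the plane section through this point gives a Mori model of degree $6$. Blowing up a general point of degree $5$ of the plane and contracting the conic through it gives one of degree $5$. So each of the four sets provides a model $X$ with a general closed point of degree $r=K_X^2-1$.

It remains to see that a general set of $r$ points of $X_{\kb}$ has trivial stabiliser. In degree $5$ this holds because the automorphism group is finite. In degrees $9$, $8$ and $6$ we have $r\geq5$, and an automorphism that fixes $r-3=5$, $4$ or $2$ general points respectively is trivial. The permutations of a general $r$-tuple that are induced by automorphisms form a normal subgroup of $\mathfrak S_r$. This subgroup contains no $3$-cycle, so it is trivial. Hence $\Lambda=\{1\}$.
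\end{proof}

Suppose that $\Delta(k)$ contains none of the four sets. Then $k$ is infinite, and $G_e=G$ by Proposition~\ref{links} and Lemma~\ref{bertini}. By Theorem~\ref{B}, every automorphism of $G$ is standard.

Suppose now that $\Delta(k)$ contains one of them, and choose a Bertini link as in Lemma~\ref{bertini}. We split $G$ as in \cite{LZ}. By Proposition~\ref{complex}, each edge in the orbit of this link separates the complex. Collapse every component of the complement of these open edges to a point. This gives a tree on which $G$ acts with one orbit of edges, and $\beta$ inverts the given edge. So there is one orbit of vertices, and after translating the link we may assume that one of its ends is the component containing $\PP^2$. Let $G_1\supseteq G_e$ be the stabiliser of this component. Then
$$G=G_1\ast_\Lambda\bigl(\Lambda\times\langle\beta\rangle\bigr).$$

Define an automorphism $\alpha$ of $G$ which is the identity on $G_1$, as follows. If $\Lambda$ is trivial, choose $g\in G_1\setminus\{1\}$ and put $\alpha(\beta)=g\beta g^{-1}$. Otherwise let $z$ be the involution of $\Lambda$ and put $\alpha(\beta)=z\beta$. In both cases $\alpha\neq\mathrm{id}$.

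The group $B(k(y))$ lies in $G_e$, since its elements factor into links of types (a) and (b). So $\alpha$ is the identity on $B(k(y))$. By Lemma~\ref{cent}, the only standard automorphism with this property is the identity. Hence $\alpha$ is not standard, and Theorem~\ref{A} is proved. \qed

\end{document}
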